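\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[KP-II with almost periodic and stationary data]
{Global solutions of the KP-II equation for large almost periodic and stationary data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Motivated by the description of wave fields which decay in no direction, we study the KP-II equation with almost periodic data and with stationary random data. We prove that every Bohr almost periodic function of $x$, perturbed by an absolutely convergent trigonometric series in $(x,y)$ with zero mean in $x$, generates a global solution. No smallness and no arithmetic condition on the frequencies are required. The solution is almost periodic in the sense of Besicovitch, conserves its mean square, depends continuously on the data, and is the common limit of all periodic approximations. We also construct a global solution with conserved mean square for every stationary random field of finite variance and zero mean in $x$.
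\end{abstract}
\maketitle

\section{Introduction}
\subsection{Presentation of the problem}
The KP-II equation
\begin{equation}\label{KP}
(u_t+u_{xxx}+6uu_x)_x+3u_{yy}=0
\end{equation}
goes back to Kadomtsev and Petviashvili \cite{KP}. It describes long waves which travel along the $x$ axis and vary slowly in $y$, and it contains the Korteweg--de Vries (KdV) equation $u_t+u_{xxx}+6uu_x=0$. The waves for which it was designed do not decay at infinity.

Bourgain \cite{Bo} proved that \eqref{KP} is globally well-posed in $L^2(\T^2)$ and in $L^2(\R^2)$. We refer to \cite{HHK,HST,Chen} for rougher data and for scattering. Molinet, Saut and Tzvetkov \cite{MST} obtained global well-posedness in $L^2(\R\times\T)$ and for $L^2(\R^2)$ perturbations of KdV solitons, which gave a framework for the stability theory of \cite{MT,Mi,Po}. In each of these settings the solution, or its difference with an explicit background, is square integrable on a fundamental domain. This already excludes a superposition of three plane waves such as
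$$
u_0(x,y)=\cos x+\cos(\sqrt2\,x+y)+\cos(\sqrt3\,x-y).
$$
For such data the energy method gives a solution for a short time. The mean of $u^2$ is conserved, but the bilinear estimates of \cite{Bo,MST} are not available at this level, since the frequencies are no longer separated. Apart from explicit families such as the finite-gap solutions \cite{Kr}, we know of no global result for \eqref{KP} with large almost periodic data which depend on both variables and are not periodic.

For the KdV equation, the almost periodic Cauchy problem was put forward by Deift \cite{De}. Local solutions were constructed in \cite{Ts}. Small analytic quasi-periodic data with Diophantine frequencies were treated globally in \cite{DG,BDGL}. Large ergodic data with enough smoothness were treated in \cite{Ko,KKZ}, and white noise in \cite{KMV}. These global results, when they are not perturbative, rest on the Weyl theory of self-adjoint Schr\"odinger operators on the line. For \eqref{KP} the Lax operator is a heat operator and this theory is missing. It is also known that the KdV flow can destroy Bohr almost periodicity in space \cite{CKV}, and that almost periodicity in time can fail \cite{Fail}. One should therefore look for solutions in a wider class than that of Bohr, and the conservation of the mean square points to the class of Besicovitch.

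We construct here global solutions of \eqref{KP} in that class, for data of any size and with arbitrary frequencies.

\subsection{Statement of the results}
Let $\Gamma$ be a countable subgroup of $\R^2$, with elements $k=(\xi,\eta)$. Let $G$ be its compact dual group, with Haar probability measure and characters $e_k$. The point $z=(x,y)$ acts on $G$ by $e_k(\omega+z)=e_k(\omega)e^{ik\cdot z}$. We identify $C(G)$ and $L^2(G)$ with the spaces of Bohr and Besicovitch almost periodic functions with frequencies in $\Gamma$. In the quasi-periodic case, $G=\T^d$. For $U\in C(\R;L^2(G))$, the KP-II equation reads
\begin{equation}\label{Fourier}
\begin{cases}
\partial_t\widehat U(k)=i(\xi^3-3\eta^2/\xi)\,\widehat U(k)-3i\xi\,\widehat{U^2}(k)&\text{if }\xi\ne0,\\
\widehat U(k)=0&\text{if }\xi=0.
\end{cases}
\end{equation}
Let $\cA$ be the space of real functions
\begin{equation}\label{data}
U_0=q(x)+\phi(x,y),\qquad \phi=\sum_{k\in\Gamma,\ \xi\neq0}a_ke^{ik\cdot z},\qquad \sum|a_k|<\infty,
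\end{equation}
where $q\in C(G)$ is independent of $y$ and has mean zero. Its norm is the infimum of $\|q\|_{L^\infty}+\sum|a_k|$ over these decompositions. A nonzero mean of $q$ can be removed by a Galilean transformation.

A \emph{periodic approximation} of $U_0$ is obtained by truncating the series and moving the frequencies onto a lattice. Precisely, it consists of:
\begin{itemize}
\item real trigonometric polynomials $q_n$, $\phi_n$ as in \eqref{data}, such that $q_n\to q$ uniformly and the coefficients of $\phi_n$ converge to $(a_k)$ in $\ell^1$;
\item finitely generated subgroups $\Gamma_n$, increasing to $\Gamma$, which contain the frequencies of $q_n$ and $\phi_n$;
\item additive maps $A_n$ from $\Gamma_n$ to rectangular lattices of $\R^2$, with $A_nk\to k$ for every $k$, which keep the frequencies of $q_n$ on the line $\eta=0$ and send no frequency of $q_n$ or $\phi_n$ to the line $\xi=0$.
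\end{itemize}
Such approximations exist: complete a basis of $\Gamma_n\cap\{\eta=0\}$ to a basis of $\Gamma_n$, and replace its elements by nearby rational vectors. For $\omega\in G$, the function
\begin{equation}\label{un}
u_n^\omega(z)=\sum_k\widehat{(q_n+\phi_n)}(k)\,e_k(\omega)\,e^{iA_nk\cdot z}
\end{equation}
is doubly periodic. We denote by $\Phi_t$ the periodic flow of \cite{Bo} and set $U_n(t,\omega)=(\Phi_tu_n^\omega)(0)$.

\begin{thm}\label{theo1}
For every $U_0\in\cA$ there is $U\in C(\R;L^2(G))$ such that, for every periodic approximation of $U_0$ and every $T>0$,
$$
U_n\longrightarrow U\qquad\text{in }C([-T,T];L^2(G)).
$$
It has the following properties.
\begin{enumerate}[\rm(i)]
\item $U$ solves \eqref{Fourier} and $U(0)=U_0$. For almost every $\omega$, the function $U(t,\omega+z)$ solves \eqref{KP} in $\mathcal D'(\R^3)$.
\item One has $\|U(t)\|_{L^2(G)}=\|U_0\|_{L^2(G)}$ for all $t$, and
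$$
\lim_{R\to\infty}\ \sup_{t\in\R}\sum_{|\xi|+|\eta/\xi|>R}|\widehat U(t,k)|^2=0.
$$
\item The map $U_0\mapsto U$ is continuous from $\cA$ to $C([-T,T];L^2(G))$.
\item If $U'\in C([0,T];L^2(G))$ solves \eqref{Fourier} with the same datum, and $U'$, $\partial_xU'$ are bounded, then $U'=U$ on $[0,T]$.
\end{enumerate}
\end{thm}

The theorem covers all quasi-periodic data in $H^s(\T^d)$, $s>d/2$, with zero mean in $x$. By (iv), it continues the classical local solution for all times. For $\phi=0$, it solves the KdV equation globally for every Bohr almost periodic datum.

Our second result requires only a finite mean square. A random field is called stationary if its law is invariant under the translations of $\R^2$.

\begin{thm}\label{theo2}
Let $u_0$ be a real measurable stationary random field on $\R^2$ such that $\E\,u_0(0)^2<\infty$ and $L^{-1}\int_0^Lu_0(x,0)\,dx\to0$ in mean square as $L\to\infty$. Then there is, on some probability space, a measurable random field $u(t,z)$, $t\in\R$, which is stationary in $z$, solves \eqref{KP} in $\mathcal D'(\R^3)$ almost surely, and is such that $u(0)$ has the law of $u_0$. It is uniformly continuous on $\R^3$ in mean square, and
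$$
\E\,u(t,z)^2=\E\,u_0(0)^2,\qquad\forall\,t\in\R .
$$
\end{thm}

Both theorems rest on an a priori estimate which is uniform in time and in the size of the torus. It comes from the sums of the first $N$ Floquet exponents of the heat operator, with $N$ proportional to the period. These sums are conserved. They are also the free energies of $N$ non-intersecting paths in the potential $u$, and this allows us to estimate them without perturbation theory. The spectral theory of the periodic heat operator is due to Krichever \cite{Kr}, and the link between spectral curves and free energies is familiar from the dimer model \cite{KOS}.

This estimate gives no compactness in $L^2(G)$, because the frequencies accumulate. To prove convergence we follow the principle of the method of commuting flows of Killip and Vi\c san \cite{KV}. We replace their flows by iterated Darboux transformations, which formally act as shifts of the KP times \cite{Miwa}. The associated Miura map was used for \eqref{KP} in \cite{KM,MT,Po}. Each transformation is governed by a forced Burgers equation, and compactness comes from the uniqueness of its stationary solutions.

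\begin{rem}
The uniqueness in Theorem~\ref{theo1} is that of the limit of periodic solutions, together with {\rm(iv)}. We do not prove uniqueness among all solutions in $C(\R;L^2(G))$, nor that smooth data remain smooth. Theorem~\ref{theo2} is an existence result, of the same kind as the homogeneous statistical solutions of \cite{VF}. We do not claim there that $u(t)$ is a function of $u(0)$.
\end{rem}

\subsection{Organization of the paper}
Section 2 contains the a priori estimate on large tori. In Section 3 we approximate the flow by Darboux transformations, pass to the limit in these transformations, and prove Theorem~\ref{theo1}. Theorem~\ref{theo2} is deduced from Section 2 in Section 4.

\subsection{Notations}
We denote by $\cP(L,L')$ the set of smooth real functions with periods $L$ in $x$ and $L'$ in $y$ which have zero mean in $x$ for every $y$. On this set $\partial_x^{-1}$ is the primitive with zero mean. By \cite{Bo}, whose proof does not depend on the periods, the equation $u_t+u_{xxx}+6uu_x+3\partial_x^{-1}u_{yy}=0$ defines a global flow $\Phi_t$ on $\cP(L,L')$. This flow is continuous in every Sobolev norm and conserves the $L^2$ norm.

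The mean of a periodic function $f$ is $\av f$. An \emph{ensemble} is a random element of a fixed $\cP(L,L')$ with a translation invariant law. For a random function $f$ with periodic modulus we set
$$
\|f\|_p=\big(\E\av{|f|^p}\big)^{1/p}.
$$
We fix an even smooth function $\chi$ with $\one_{[-1,1]}\le\chi\le\one_{[-2,2]}$. The Fourier multipliers $Q_R$ and $P_R$ have symbols
$$
\chi\big(\eta/(R\xi)\big)\qquad\text{and}\qquad\chi(\xi/R)\,\chi\big(\eta/(R\xi)\big),
$$
taken to be zero for $\xi=0$. By the Mikhlin theorem and transference, a symbol which is a smooth homogeneous function of degree zero of $(R\xi,\eta)$ is bounded for $\|\cdot\|_p$, $1<p<\infty$, uniformly in $R$, $L$, $L'$. We write $A\lesssim B$ for $A\le CB$, and $s_+=\max(s,0)$.

\section{An a priori estimate on large tori}
The KP-II equation is the compatibility condition of
\begin{align}
\psi_y&=\psi_{xx}+u\psi,\label{heat}\\
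\psi_t&=-4\psi_{xxx}-6u\psi_x-3(u_x+\partial_x^{-1}u_y)\psi.\label{lax}
\end{align}
For $u\in\cP(L,L')$, let $M_u:\psi(\cdot,0)\mapsto\psi(\cdot,L')$ be the monodromy operator of \eqref{heat}. It is compact on $L^2(\R/L\Z)$. We write the moduli of its eigenvalues, with algebraic multiplicities, as $e^{L'\gamma_j(u)}$ with $\gamma_1\ge\gamma_2\ge\cdots$, and we set $S_N=\gamma_1+\dots+\gamma_N$. Thus $e^{L'S_N}$ is the spectral radius of the exterior power $\Lambda^NM_u$.

Two elements of $\cP(L,L')$ are called \emph{isospectral} if they have the same exponents $\gamma_j$ and the same mean square. For ensembles this is required sample by sample. The right-hand side of \eqref{lax} is the sum of a skew-adjoint operator and a bounded one. At $y=0$ it generates an invertible evolution which conjugates $M_u$ to $M_{\Phi_tu}$. Hence $\Phi_tu$ is isospectral to $u$.

Consider a sequence of ensembles $u_n$ with $\sup_n\|u_n\|_2<\infty$, whose periods $L_n$ in $x$ tend to infinity. We call it \emph{regular} if, for every $\varepsilon>0$, there are smooth random functions $g_n$ with the periods of $u_n$ such that
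\begin{equation}\label{regular}
\limsup_{n\to\infty}\|u_n-\partial_xg_n\|_2\le\varepsilon,
\end{equation}
and whose first and second derivatives are bounded independently of $n$ and of the sample. The aim of this section is the following estimate.

\begin{pro}\label{propo1}
Let $(u_n)$ be regular. For every $\varepsilon>0$ there is $R$ such that, for all large $n$, every ensemble $u$ isospectral to $u_n$ satisfies
$$
\|u-P_Ru\|_2+\|u\,\one_{|u|>R}\|_2\le\varepsilon .
$$
\end{pro}

Let $F(\gamma)=e^\gamma$ for $\gamma\le1$ and $F(\gamma)=e\gamma$ for $\gamma\ge1$, so that
\begin{equation}\label{F}
F(\gamma/K^2)=K^{-4}\int_{-\infty}^{K^2}(\gamma-s)_+\,e^{s/K^2}\,ds .
\end{equation}
We will use the conserved quantity
$$
D_K(u)=\frac{4\sqrt\pi\,K^3}{L}\sum_j\Big[F\big(\gamma_j(u)/K^2\big)-F\big(\gamma_j(0)/K^2\big)\Big].
$$
For large $K$ it is close to $\av{u^2}$ on regular data. On the other hand, it hardly sees the part of $u$ where $|\xi|$, $|\eta/\xi|$ or $|u|^{1/2}$ is much larger than $K$.

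\subsection{Three lemmas}
The first lemma is a lower bound of Donsker--Varadhan type \cite{DV}. It uses the positivity discovered by Karlin and McGregor \cite{KMG} and the orbitals of Harriman \cite{Ha}.

\begin{lem}\label{le1}
Let $N$ be odd and $\xi_j=2\pi j/L$ for $|j|<N/2$. Let $\Theta-x$ be smooth with periods $(L,L')$, and assume $b:=\Theta_x>0$. Then
$$
S_N(u)\ge N\Big\langle ub-(\partial_x\sqrt b)^2-\frac{\Theta_y^2}{4b}\Big\rangle-\av{b^3}\sum_j\xi_j^2 .
$$
\end{lem}

\begin{proof}
The operator $\Lambda^NM_u$ is the monodromy of $\Psi_y=\Delta\Psi+\mathcal U\Psi$, where $\mathcal U=\sum_iu(x_i,y)$, acting on antisymmetric functions on $(\R/L\Z)^N$. This is the Dirichlet problem on the complement of the diagonals $x_i=x_j$. Since $N$ is odd,
$$
\Psi_0=\prod_{i<j}\sin\frac{\pi(x_j-x_i)}{L}
$$
is periodic and is a multiple of $\det(e^{i\xi_jx_i})$. By the maximum principle, $\Lambda^NM_u$ preserves the cone $\{\Psi\Psi_0\ge0\}$, and the image of $\Psi_0$ dominates a positive multiple of $\Psi_0$. The Krein--Rutman theorem then gives a smooth $y$-periodic solution of
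$$
\Psi_y+S_N\Psi=\Delta\Psi+\mathcal U\Psi
$$
in this cone. By the strong maximum principle it vanishes only on the diagonals.

Let $m(\cdot,y)$ be the squared modulus of the normalized Slater determinant of the orthonormal functions $\sqrt{b/L}\,e^{i\xi_j\Theta}$. It is a probability density which vanishes on the diagonals, and its one-dimensional marginals are $b/L$. It is the pull-back of a fixed density by $x_i\mapsto\Theta(x_i,y)$, so that
$$
m_y+\operatorname{div}(mX)=0,\qquad X_i=-(\Theta_y/b)(x_i,y).
$$
Off the diagonals, $H=\log(|\Psi|+\varepsilon)$ satisfies
$$
(S_N-\mathcal U)\frac{|\Psi|}{|\Psi|+\varepsilon}=\Delta H+|\nabla H|^2-H_y .
$$
We multiply by $m$, integrate in the $x_i$ and average in $y$. There is no boundary term, and the right-hand side gives
$$
\int m|\nabla H|^2-\nabla H\cdot(\nabla m-mX)\ \ge\ -\int|\nabla\sqrt m|^2-\frac14\int m|X|^2+\frac12\int X\cdot\nabla m .
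$$
The last term is the average of $\frac12\frac{d}{dy}\int m\log m$, so it vanishes. The first integral is the sum of the kinetic energies of the orbitals, namely $N\av{(\partial_x\sqrt b)^2}+\av{b^3}\sum\xi_j^2$. Finally $\int m|X|^2=N\av{\Theta_y^2/b}$ and $\int m\,\mathcal U=N\av{ub}$. We conclude by letting $\varepsilon\to0$.
\end{proof}

The second lemma reduces upper bounds to a self-adjoint problem in one variable. For a bounded real function $V$ on $\R/L\Z$, set
$$
d_K(V)=\frac{4\sqrt\pi\,K^3}{L}\Big[\Tr F\big(K^{-2}(\partial_x^2+V)\big)-\Tr F\big(K^{-2}\partial_x^2\big)\Big].
$$

\begin{lem}\label{le2}
For every smooth real $g$ with periods $(L,L')$,
$$
D_K(u)\le\frac1{L'}\int_0^{L'}d_K\big((u-g_y+g_x^2)(\cdot,y)\big)\,dy .
$$
\end{lem}

\begin{proof}
The substitution $\psi=e^g\varphi$ conjugates the monodromy and turns \eqref{heat} into
$$
\varphi_y=(\partial_x^2+u-g_y+g_x^2)\varphi+(2g_x\partial_x+g_{xx})\varphi .
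$$
The second operator is skew-symmetric. Let $\nu_1(y)\ge\nu_2(y)\ge\cdots$ be the eigenvalues of the first. The $L^2$ energy estimate on antisymmetric functions shows that $S_N$ is at most the mean of $\nu_1+\dots+\nu_N$. Hence $\sum_j(\gamma_j-s)_+=\max_{N\ge0}(S_N-Ns)$ is at most the mean of $\sum_j(\nu_j-s)_+$. It remains to use \eqref{F}.
\end{proof}

The third lemma is a Lieb--Thirring inequality at positive density, in the spirit of \cite{FLLS}. Set
$$
\sigma(\xi)=\int_0^1e^{-s(1-s)\xi^2}\,ds,\qquad c_K=\frac{4\sqrt\pi\,K}{L}\Tr e^{\partial_x^2/K^2}.
$$
Then $0<\sigma\le1$, $\sigma$ tends to zero at infinity, and $c_K/K^2\to2$ as $KL\to\infty$.

\begin{lem}\label{le3}
Let $0<\theta<1/2$. If $KL$ is large enough depending on $\theta$, then for all bounded real $V$, $W$ on $\R/L\Z$,
\begin{multline*}
d_K(V+W)\le c_K\av{V+W}+(1+C\theta)\av{V\,\sigma(D_x/K)V}\\
+C_\theta\big\langle K^{-2}|V|^3+K^2|W|+K|W|^{3/2}\big\rangle .
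\end{multline*}
\end{lem}

\begin{proof}
By scaling we take $K=1$ and $L\ge1$. The functional $d(V)=d_1(V)-c_1\av V$ is convex, because $F$ is.

Suppose first that $|V|\le1$. Then $F(\partial_x^2+V)=e^{\partial_x^2+V}$. We expand the exponential in the Feynman--Kac formula. The linear term gives $c_1\av V$, and the terms of order at least three give $O(\av{|V|^3})$ by Jensen's inequality. The quadratic term gives
$$
\frac{2\sqrt\pi}{L}\sum_\xi|\widehat V(\xi)|^2\int_0^1e^{-s(1-s)\xi^2}\sum_{\zeta\in(2\pi/L)\Z}e^{-(\zeta+s\xi)^2}\,ds .
$$
By Poisson summation the last sum is at most $\Tr e^{\partial_x^2}$. Therefore
\begin{equation}\label{small}
d(V)\le\tfrac12c_1\av{V\sigma(D_x)V}+C\av{|V|^3}\qquad\text{if }|V|\le1 .
\end{equation}

We next claim that, for every $W$,
\begin{equation}\label{large}
d(W)\lesssim\av{|W|+|W|^{3/2}} .
\end{equation}
By monotonicity it suffices to bound $d_1(W)$ for $W\ge0$. Let $(\nu_j,\varphi_j)$ be the eigenvalues and real orthonormal eigenfunctions of $\partial_x^2+W$. For an integer $l\ge1$, define the periodic functions
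$$
\rho_l=\sum_{\nu_j>-l}\varphi_j^2,\qquad \tau_l=\sum_{\nu_j>-l}(\varphi_j')^2 .
$$
By convexity, $d_1(W)\lesssim L^{-1}\Tr WF'(\partial_x^2+W)\lesssim\sum_le^{-l}\av{W\rho_l}$.

The Lieb--Thirring inequality \cite{LT} states that $\int(\sum f_j^2)^3\lesssim\sum\int(f_j')^2$ whenever $\sum f_j\otimes f_j\le1$ on $L^2(\R)$. We apply it to the $\varphi_j$ multiplied by cut-offs supported in unit intervals, and sum with the weight $w(x)=1/\cosh(x-x_0)$. Together with the eigenvalue equation, this gives
$$
\int_\R w\rho_l^3\lesssim\int_\R w(\tau_l+\rho_l),\qquad \int_\R w\tau_l\le\int_\R\big(w(W+l)+\tfrac12w''\big)\rho_l .
$$
Hence, by Young's inequality,
$$
\int_\R w(\rho_l^3+\tau_l)\lesssim l^{3/2}+\alpha(x_0),\qquad \alpha(x_0):=\int_\R wW^{3/2}.
$$
Let $I$ be the unit interval centered at $x_0$. If $\alpha(x_0)\le1$, then $\sup_I\rho_l\lesssim\int_I(\rho_l+\tau_l)\lesssim l^{3/2}$. If $\alpha(x_0)>1$, then $\int_IW\rho_l\lesssim l^{1/2}\alpha(x_0)$ by H\"older's inequality. In both cases
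$$
\int_IW\rho_l\lesssim l^{3/2}\Big(\int_IW+\alpha(x_0)\Big).
$$
Averaging in $x_0$ and summing in $l$ yields \eqref{large}.

For general $V$, let $V_1=V\one_{|V|\le1/2}$ and $V_2=V-V_1$. By convexity,
$$
d(V+W)\le(1-\theta)\,d\Big(\frac{V_1}{1-\theta}\Big)+\theta\,d\Big(\frac{V_2+W}{\theta}\Big).
$$
We apply \eqref{small} and \eqref{large}. The lemma follows, since $|V_2|+|V_2|^{3/2}+V_2^2\lesssim|V|^3$ and $\av{V_1\sigma(D_x)V_1}\le(1+\theta)\av{V\sigma(D_x)V}+C_\theta\av{V_2^2}$.
\end{proof}

\subsection{Proof of Proposition \ref{propo1}}
Fix $0<\varepsilon<1/2$. Constants may depend on $\sup_n\|u_n\|_2$. We first show that for every large $K$, and then all large $n$,
\begin{equation}\label{lower}
\E\,D_K(u_n)\ge\|u_n\|_2^2-\varepsilon .
\end{equation}
Set
$$
\Sigma_n(s)=\frac1{L_n}\sum_j\big[(\gamma_j(u_n)-s)_+-(\gamma_j(0)-s)_+\big].
$$
Clearly $\Sigma_n(s)\ge0$ for $s\ge0$. For $s=-r^2$, let $N$ be the number of $\xi\in(2\pi/L_n)\Z$ with $|\xi|\le r$. Then $N$ is odd and
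$$
L_n\Sigma_n(-r^2)\ge S_N(u_n)-S_N(0).
$$
Lemma~\ref{le1} with $\Theta=x$ shows that this is nonnegative. For $r\ge r_0$ large we may instead take $\Theta=x+g_n/(2r^2)$, with $g_n$ as in \eqref{regular}. We have $N/L_n\to r/\pi$ and $L_n^{-1}\sum\xi_j^2\to r^3/(3\pi)$. Therefore, locally uniformly in $r\ge r_0$,
$$
\E\,\Sigma_n(-r^2)\ge\frac{2\,\E\av{u_n\partial_xg_n}-\|\partial_xg_n\|_2^2-C_\varepsilon r^{-2}}{4\pi r}-o(1)\qquad(n\to\infty).
$$
By \eqref{F}, it follows that
$$
\E\,D_K(u_n)\ge\frac{2}{\sqrt\pi\,K}\int_{r_0}^{K^2}\big(\|u_n\|_2^2-\varepsilon^2-C_\varepsilon r^{-2}\big)e^{-r^2/K^2}\,dr-o(1),
$$
which proves \eqref{lower}.

We now take $\theta=\varepsilon$ in Lemma~\ref{le3} and choose $\delta\in(0,1)$ with $C_\theta\delta\le\varepsilon$. We fix $J\ge\delta^{-2}$ values $K_1<\dots<K_J$ for which \eqref{lower} holds and the intervals $(\delta K_i^2,\delta^{-2}K_i^2]$ are disjoint. Let $n$ be large and let $u$ be isospectral to $u_n$. For one of these values $K$,
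$$
\|u\,\one_{\delta K^2<|u|\le\delta^{-2}K^2}\|_2^2\lesssim\delta^2 .
$$
Put $V=u\,\chi(u/(\delta K^2))$ and $W=u-V$. Then $V^2+W^2\le u^2$ and
\begin{equation}\label{errors}
K^{-2}\|V\|_3^3+K^2\|W\|_1+K\|W\|_{3/2}^{3/2}\lesssim\delta .
\end{equation}
For $R\ge1$ we write $V=\av V+Q_RV+g_y$, where $g$ is periodic with zero mean in $y$. The multiplier bound recalled in the introduction gives
$$
\|Q_RV\|_p+R\|g_x\|_p\lesssim\|V\|_p,\qquad p=2,3 .
$$
Since $\av V=-\av W$, we have
$$
u-g_y+g_x^2=Q_RV+\big(W-\av W+g_x^2\big),
$$
and this function has mean $\av{g_x^2}$. We apply Lemma~\ref{le2}, and then Lemma~\ref{le3} to this decomposition. The terms containing $g_x$ are at most $\varepsilon$ if $R$ is large in terms of $K_J$ and $\varepsilon$. Using \eqref{lower}, \eqref{errors} and isospectrality, we obtain
$$
\|V\|_2^2+\|W\|_2^2\le\|u\|_2^2\le\E\,D_K(u)+\varepsilon\le\|\sigma(D_x/K)^{1/2}Q_RV\|_2^2+C\varepsilon .
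$$
Thus $\|W\|_2^2\lesssim\varepsilon$. If $R'$ is large in terms of $R$ and $K_J$, the symbol of $\sigma(D_x/K)Q_R^2$ is at most $1/2$ wherever that of $P_{R'}$ differs from $1$. Hence $\|V-P_{R'}V\|_2^2\lesssim\varepsilon$ as well. Finally $u=W$ on $\{|u|>R'\}$. Since $\varepsilon$ is arbitrary, this completes the proof of Proposition~\ref{propo1}.\qed

\begin{coro}\label{coro1}
Let $(u_n)$ be regular and $\varepsilon>0$. There are $\delta>0$ and a probability density $\varrho\in C_c^\infty(\R^2)$ such that the following holds for all large $n$ and all ensembles $u$, $u'$ isospectral to $u_n$.
\begin{enumerate}[\rm(a)]
\item $\|u(\cdot+z)-u\|_2\le\varepsilon$ for $|z|\le\delta$.
\item If $\|\varrho*(u-u')\|_1\le\delta$, then $\|u-u'\|_2\le\varepsilon$.
\item $\|\Phi_tu-u\|_2\le\varepsilon$ for $|t|\le\delta$.
\end{enumerate}
\end{coro}

\begin{proof}
Part (a) holds because the symbol of $P_R$ has bounded support. Truncation at the levels $\pm R$ gives
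$$
\|u-u'\|_2\le\|u\one_{|u|>R}\|_2+\|u'\one_{|u'|>R}\|_2+\big(2R\|u-u'\|_1\big)^{1/2}.
$$
So it suffices to obtain the conclusions of (b) and (c) in the norm $\|\cdot\|_1$. For (b) this follows from (a). For (c) we write
$$
\partial_tP_R\Phi_tu=-(\partial_x^3+3\partial_x^{-1}\partial_y^2)P_R\Phi_tu-3\partial_xP_R\big((\Phi_tu)^2\big).
$$
The first operator has a bounded symbol. The symbol of $\partial_xP_R$ is compactly supported, smooth away from the origin, and homogeneous of degree one near it. Its kernel is therefore in $L^1(\R^2)$, and $\|\partial_tP_R\Phi_tu\|_1\le C_R$.
\end{proof}

\section{Global solutions for almost periodic data}
\subsection{The Darboux transformation}
Let $u\in\cP(L,L')$ and $\kappa\in\R$. By the Krein--Rutman theorem there is a unique number $\lambda_u(\kappa)$ such that \eqref{heat} has a positive solution
$$
\psi_\kappa=e^{h_\kappa},\qquad h_\kappa=\kappa x+\lambda_u(\kappa)y+\text{periodic}.
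$$
The corresponding eigenvalue is simple, and $\psi_\kappa$ is unique up to a constant factor. We set $v_\kappa=\partial_xh_\kappa$ and $\tilde v_\kappa=v_\kappa-\kappa$. Then $h=h_\kappa$ and $v=v_\kappa$ satisfy
\begin{equation}\label{burgers}
h_y=v_x+v^2+u,\qquad v_y=v_{xx}+(v^2)_x+u_x .
\end{equation}
Taking the mean, we find
\begin{equation}\label{variance}
\lambda_u(\kappa)=\av{v_\kappa^2}=\kappa^2+\av{\tilde v_\kappa^2}.
\end{equation}
If $H$ is smooth and periodic, evaluation of \eqref{burgers} at a maximum point of $h_\kappa-\kappa x-\lambda_u(\kappa)y-H$ gives
\begin{equation}\label{barta}
\lambda_u(\kappa)\le\max\big(H_{xx}+(\kappa+H_x)^2-H_y+u\big).
\end{equation}
For $\kappa>0$ we define
$$
B_\kappa u=u+2\partial_xv_\kappa,\qquad (\cT_\kappa u)(x,y)=(B_\kappa u)\Big(x+\frac1\kappa,\,y+\frac1{2\kappa^2}\Big).
$$

\begin{lem}\label{darboux}
The function $v_\kappa$ is strictly increasing in $\kappa$, and $\av{(\partial_xv_\kappa)^2}\le\av{u^2}$. The functions $B_\kappa u$ and $\Phi_tu$ are isospectral to $u$ and have the same $\lambda_u$. Along the flow, $\psi_a$ can be normalized so as to solve \eqref{lax}. Then $B_\kappa\Phi_tu$ is a solution of the KP-II equation, and $(v_\kappa-v_a)\psi_a$ solves its system \eqref{heat}--\eqref{lax}.
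\end{lem}

\begin{proof}
The difference $w=v_a-v_b$ is a periodic solution of $w_y=w_{xx}+((v_a+v_b)w)_x$. Such solutions are multiples of a positive one, and $\av w=a-b$. This gives the monotonicity. Next,
$$
\av{v_x(u+v_x)}=\av{h_{xx}(h_y-h_x^2)}=0,
$$
which gives the bound on $v_x$ and the equality $\av{(B_\kappa u)^2}=\av{u^2}$.

Along the flow, apply the operator \eqref{lax} to $\psi_a$, that is, subtract its right-hand side from $\partial_t\psi_a$. The result solves \eqref{heat} and has the form $(y\,\partial_t\lambda_u(a)+\text{periodic})\psi_a$. By simplicity of the eigenvalue, $\partial_t\lambda_u(a)=0$ and the result is a multiple of $\psi_a$. A time dependent normalization removes it.

The last assertion is the classical Darboux covariance \cite{MS}: the operator $v_\kappa-\partial_x$ maps solutions of \eqref{heat}, respectively of \eqref{heat}--\eqref{lax}, for $u$ to solutions for $B_\kappa u$. Since $\kappa\ne0$, this operator is invertible on smooth $L$-periodic functions, so it conjugates the two monodromies. Finally $|v_\kappa-v_a|\psi_a$ is positive for $a\neq\kappa$, so that $\lambda_{B_\kappa u}(a)=\lambda_u(a)$. The case $a=\kappa$ follows by continuity.
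\end{proof}

\subsection{The principal exponent of the data}
From now on we fix $U_0\in\cA$ and a periodic approximation. With $\omega$ distributed according to Haar measure, \eqref{un} defines ensembles $u_n$, and $\|u_n\|_2\to\|U_0\|_{L^2(G)}$. Replacing the periods by multiples, we may assume $L_n\to\infty$. The sequence is regular, since $U_0$ is a uniform limit of trigonometric polynomials with no frequency on $\xi=0$.

As in the homogenization of Hamilton--Jacobi equations \cite{KRV}, we define
$$
\lambda(\kappa)=\inf_H\max_G\big(H_{xx}+(\kappa+H_x)^2-H_y+U_0\big),
$$
where $H$ runs over the real trigonometric polynomials on $G$. This function is convex, and $0\le\lambda(\kappa)-\kappa^2\le\max U_0$. By \eqref{barta},
\begin{equation}\label{usc}
\limsup_{n\to\infty}\E\,\lambda_{u_n}(\kappa)\le\lambda(\kappa).
\end{equation}
We call $\kappa$ \emph{extreme} if it is not interior to an interval on which $\lambda$ is affine. The next lemma is the only place where the summability in \eqref{data} is used.

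\begin{lem}\label{exponent}
One has
\begin{equation}\label{tail}
\lim_{R\to\infty}\limsup_{n\to\infty}\ \E\int_{|\kappa|>R}\big(\lambda_{u_n}(\kappa)-\kappa^2\big)\,d\kappa=0 .
\end{equation}
Moreover there are extreme points $\kappa_j\to+\infty$ such that
\begin{equation}\label{sharp}
\limsup_{j\to\infty}4\kappa_j^2\big(\lambda(\kappa_j)-\kappa_j^2\big)\le\|U_0\|_{L^2(G)}^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal L=\partial_x^2+2\kappa\partial_x-\partial_y$. Its symbol vanishes only at $k=0$, and the expression in \eqref{barta} equals $\kappa^2+\mathcal LH+H_x^2+u$. If $\mathcal LH=-e^{ik\cdot z}$ with $\xi\neq0$, then
$$
H_x=-\frac{e^{ik\cdot z}}{2(\kappa-s_k)+i\xi},\qquad s_k=\frac{\eta}{2\xi}.
$$
If $\mathcal LH=-f(x)$, where $f$ is a trigonometric polynomial of mean zero, then $H_x=-(2\kappa+\partial_x)^{-1}f$ and $|H_x|\le\|f\|_{L^\infty}/(2|\kappa|)$.

For $u_n$, we choose $H$ so that $\mathcal LH$ cancels $q_n$ and those modes of $\phi_n$ for which $|\kappa-s_{A_nk}|>1$. By \eqref{barta} and the Cauchy--Schwarz inequality,
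$$
\lambda_{u_n}(\kappa)-\kappa^2\lesssim\frac1{\kappa^2}+\sum_k\frac{|\widehat{\phi_n}(k)|}{1+(\kappa-s_{A_nk})^2}.
$$
This gives \eqref{tail}, because $\widehat{\phi_n}$ converges in $\ell^1$ and $s_{A_nk}\to s_k$.

Next, write $U_0=P+q'+\sum a_k'e_k$, where $P$ is a trigonometric polynomial in $\cA$ and $\|q'\|_{L^\infty}+\sum|a_k'|\le\varepsilon$. Set
$$
\beta(\kappa)=\sum_k|a_k'|\min\Big(\frac{\kappa}{|\kappa-s_k|},\,\kappa^2\Big).
$$
For $K\ge2$ we have $\int_K^{K^2}\beta(\kappa)\,d\kappa/\kappa\lesssim\varepsilon\log K$. So there are arbitrarily large $\kappa$ with $\beta(\kappa)\lesssim\varepsilon$. Fix one. At the price of an arbitrarily small error in $\lambda(\kappa)$, we may assume that $q'$ and the series are trigonometric polynomials. We define $H$ by
$$
\mathcal LH=-P-q'-\sum_{|\kappa-s_k|>1/\kappa}a_k'e_k-\frac{P^2-\int_GP^2}{4\kappa^2}.
$$
The sum of the omitted modes is at most $\beta(\kappa)/\kappa^2$, and
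$$
H_x=-\frac{P}{2\kappa}+O\Big(\frac\varepsilon\kappa\Big)+O_P\Big(\frac1{\kappa^2}\Big).
$$
Hence $4\kappa^2(\lambda(\kappa)-\kappa^2)\le\int_GP^2+O(\varepsilon)+O_P(1/\kappa)$. This proves \eqref{sharp} for some sequence $\kappa_j\to\infty$.

On an interval where $\lambda$ is affine, $\lambda(\kappa)-\kappa^2$ has second derivative $-2$. Since this function is bounded, these intervals have bounded length, and on each of them the minimum is attained at an endpoint. Replacing $\kappa_j$ by such an endpoint makes it extreme and preserves \eqref{sharp}.
\end{proof}

\subsection{Approximation of the flow by Darboux transformations}
Let $\cO_n$ be the set of ensembles obtained from $u_n$ by finitely many translations and maps $\Phi_t$, $B_\kappa$. They are isospectral to $u_n$ and have the exponent $\lambda_{u_n}$. In this subsection $\kappa=\kappa_j$. A quantity $X$ depending on $j$, $n$ and $u\in\cO_n$ is said to be $o(1)$ if
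$$
\lim_{j\to\infty}\limsup_{n\to\infty}\sup_{u\in\cO_n}|X|=0,
$$
and $O(1)$ has the analogous meaning.

\begin{pro}\label{propo2}
For every $T>0$,
$$
\sup_{0\le t\le T}\big\|\Phi_tu-\cT_\kappa^{\lfloor12\kappa^3t\rfloor}u\big\|_2=o(1).
$$
\end{pro}

We first control the functions $v_a$.

\begin{lem}\label{moments}
For $u\in\cO_n$ and $R\ge|a|$,
\begin{equation}\label{cube}
\|v_a\one_{|v_a|>4R}\|_3^3\le16\,\E\int_{|s|>R}\big(\lambda_{u_n}(s)-s^2\big)\,ds .
\end{equation}
Moreover,
\begin{equation}\label{strong}
\|\tilde v_\kappa\|_3+\|2\kappa\tilde v_\kappa+u\|_2=o(1).
\end{equation}
\end{lem}

\begin{proof}
At a point where $v_a>4R$, monotonicity gives $\tilde v_s\ge v_a/2$ for $v_a/4\le s\le v_a/2$. Hence $\int_R^\infty\tilde v_s^2\,ds\ge v_a^3/16$ there. Negative values are treated in the same way, and \eqref{cube} follows from \eqref{variance}.

Write $\tilde v=\tilde v_\kappa$. By \eqref{variance}, \eqref{usc} and \eqref{sharp},
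\begin{equation}\label{norm}
4\kappa^2\|\tilde v\|_2^2\le\|u\|_2^2+o(1).
\end{equation}
Where $|v_\kappa|\le4\kappa$ we have $|\tilde v|^3\le5\kappa\tilde v^2$. Elsewhere we use \eqref{cube} with $a=R=\kappa$, and \eqref{tail}. This gives $\|\tilde v\|_3=o(1)$.

Let $f=2\kappa\tilde v+u$. Then $\|f\|_2=O(1)$ and $f_x=\tilde v_y-\tilde v_{xx}-(\tilde v^2)_x$. For fixed $R$, the function $p=P_R(u\one_{|u|\le R})$ satisfies
$$
\E\av{pf}=\E\av{(\partial_x^{-1}p_y+p_x)\tilde v}-\E\av{p\,\tilde v^2}=o(1),
$$
because $\|\partial_x^{-1}p_y+p_x\|_2+\|p\|_3\le C_R$. By Proposition~\ref{propo1}, $\|u-p\|_2$ is small for large $R$. Hence $\E\av{uf}=o(1)$, and by \eqref{norm}
$$
\|f\|_2^2=4\kappa^2\|\tilde v\|_2^2-\|u\|_2^2+2\,\E\av{uf}\le o(1).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{propo2}]
Fix $b<a$. We use the bounded unknown
$$
Z=e^{iX},\qquad X=\log(\psi_a/\psi_b),
$$
where $\psi_a$ and $\psi_b$ solve \eqref{lax}. Put $p_m=v_a^m-v_b^m$ and $w=p_1$. The nonlocal term of \eqref{lax} cancels in $X_t$, and we find
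\begin{equation}\label{X}
X_x=w,\qquad X_y=w_x+p_2,\qquad X_t=-4w_{xx}-6\partial_xp_2-4p_3-6uw .
\end{equation}
By Lemmas \ref{darboux} and \ref{moments}, the norms $\|v_a\|_3$, $\|v_b\|_3$, $\|w_x\|_2$ are $O(1)$. Hence $\|\nabla Z\|_1=O(1)$. After one integration by parts in $Z_t=iZX_t$, we also get
\begin{equation}\label{lip}
\|\varrho*Z_t\|_1=O(1)\qquad\text{for every }\varrho\in C_c^\infty(\R^2).
\end{equation}

\emph{Step 1. One transformation.} Let $\tau=1/(12\kappa^3)$. The Taylor polynomial of degree three in $1/\kappa$ of the shift of $(t,x,y)$ by $(\tau,-1/\kappa,-1/(2\kappa^2))$ is
$$
\mathcal S=1-\frac{\partial_x}{\kappa}+\frac{\partial_x^2-\partial_y}{2\kappa^2}+\frac1{\kappa^3}\Big(\frac{\partial_t}{12}+\frac{\partial_x\partial_y}{2}-\frac{\partial_x^3}{6}\Big).
$$
From \eqref{X} we compute
$$
\mathcal SX-X=-\frac{p_1}{\kappa}-\frac{p_2}{2\kappa^2}-\frac{p_3}{3\kappa^3}-\frac{uw}{2\kappa^3}.
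$$
The first three terms are those of the expansion of $\log\frac{\kappa-v_a}{\kappa-v_b}$. Taylor expansion commutes with composition, so
$$
\mathcal SZ=Z\Big(\Pi-\frac{iuw}{2\kappa^3}\Big),
$$
where $\Pi$ is the Taylor polynomial of degree three in $1/\kappa$ of $\big(\frac{\kappa-v_a}{\kappa-v_b}\big)^i$.

For $\kappa>a$, Lemma~\ref{darboux} shows that the unknown associated with $B_\kappa u$ is
$$
Z^+=Z\Big(\frac{\kappa+\tilde v_\kappa-v_a}{\kappa+\tilde v_\kappa-v_b}\Big)^i=:Z\Big(\Pi+\frac{iw\tilde v_\kappa}{\kappa^2}+\frac{\mathcal R}{\kappa^3}\Big),
$$
the fraction being positive. With $\mu=|v_a|+|v_b|$, we have
$$
|\mathcal R|\lesssim\mu^3\min(1,\mu/\kappa)+\mu^2|\tilde v_\kappa|+|\tilde v_\kappa|^3 .
$$
Where $\mu+|\tilde v_\kappa|\le\kappa/4$ this is Taylor's formula. Elsewhere we bound each term separately, using $|Z^+|=1$. Lemma~\ref{moments} and \eqref{tail} give $\|\mathcal R\|_1=o(1)$, and then
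\begin{equation}\label{onestep}
\kappa^3\|Z^+-\mathcal SZ\|_1\le\|\mathcal R\|_1+\|w\|_2\,\|2\kappa\tilde v_\kappa+u\|_2=o(1).
\end{equation}

\emph{Step 2. Iteration.} Let $Z_l(t)$ be the unknown associated with $\cT_\kappa^l\Phi_tu$, normalized so that $Z_{l+1}$ is the translate of $Z_l^+$. All these functions are the product of a periodic function and one and the same exponential, so their differences have periodic moduli. Let $Y_l=\varrho*Z_l$ with $\varrho\in C_c^\infty(\R^2)$. Its spatial derivatives are bounded. So \eqref{lip} and \eqref{onestep} give, uniformly in $l$ and $t$,
$$
\Big\|\partial_tY_l-\frac{Y_{l+1}-Y_l}{\tau}\Big\|_1=o(1),\qquad \|Y_{l+1}-Y_l\|_1=O(\tau).
$$
Let $\pi_l(s)=e^{-s}s^l/l!$. Differentiating $\sum_l\pi_l((t-s)/\tau)\,Y_l(s)$ in $s$, we obtain for $0\le t\le T$
$$
\Big\|Y_0(t)-\sum_l\pi_l(t/\tau)\,Y_l(0)\Big\|_1=o(1).
$$
The Poisson law $\pi(t/\tau)$ has mean and variance $t/\tau$. Hence, with $N=\lfloor t/\tau\rfloor$,
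$$
\|Y_0(t)-Y_N(0)\|_1\le o(1)+O(\sqrt\tau)=o(1).
$$
Since $\varrho$ is arbitrary and $\|\nabla Z_l\|_1=O(1)$, we conclude that $\|Z_0(t)-Z_N(0)\|_1=o(1)$.

\emph{Step 3. Return to $u$.} Let $w$, $w'$ correspond to $\Phi_tu$ and $\cT_\kappa^Nu$, and let $\zeta=Z_0(t)/Z_N(0)$. Then $\|\zeta-1\|_2=o(1)$ and
$$
w-w'=-i\zeta_x+(w-w')(1-\zeta).
$$
So $\|\varrho*(w-w')\|_1=o(1)$ for every $\varrho\in C_c^\infty(\R^2)$. Given $\varepsilon$, take $\varrho$ and $\delta$ from Corollary~\ref{coro1}. By \eqref{strong} we can choose first $b$ and then $a$ among the $\kappa_j$, so large that for all large $n$ and all $u\in\cO_n$
$$
\|u-2b\,(v_a-v_b-a+b)\|_2\le\|u+2b\tilde v_b\|_2+2b\|\tilde v_a\|_2\le\delta/3 .
$$
Then $\|\varrho*(\Phi_tu-\cT_\kappa^Nu)\|_1\le2\delta/3+o(1)$, and Corollary~\ref{coro1}(b) completes the proof of Proposition~\ref{propo2}.
\end{proof}

\subsection{Convergence of the Darboux transformations}
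\begin{pro}\label{propo3}
Let $\kappa>0$ be extreme and $l\ge0$. Then $U_n^l(\omega):=(B_\kappa^lu_n^\omega)(0)$ converges in $L^2(G)$ to a limit $U^l$ which does not depend on the periodic approximation.
\end{pro}

Translating the periodic field by $z$ multiplies the $k$-th Fourier coefficient of $U_n^l$ by $e^{iA_nk\cdot z}$. So the conclusion implies that
\begin{equation}\label{shift}
(B_\kappa^lu_n^\omega)(z)\longrightarrow U^l(\omega+z)\quad\text{in }L^2(G),\text{ locally uniformly in }z .
\end{equation}

Let $\mathcal W$ be the space of functions $h$ on $\R^2$ with $h,h_{xx},h_y\in L^2_{\rm loc}$. Its elements are continuous and satisfy $h_x\in L^6_{\rm loc}$. A \emph{stationary solution of level $l$} is a random function $h\in\mathcal W$, defined modulo constants on a probability space which also carries $\omega$, such that:
\begin{itemize}
\item $e^h$ solves \eqref{heat} with $u(z)=U^l(\omega+z)$;
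\item the law of $(\omega,h)$ is invariant under translations;
\item $v=h_x$ satisfies $\E(v^2+|v_x|)<\infty$.
\end{itemize}
By \eqref{burgers}, $\E|h_y|<\infty$. By the ergodic theorem, $h(m,0)/m$ and $h(0,m)/m$ converge almost surely as $m\to\pm\infty$ in $\Z$. We call the pair of limits $(\kappa',\lambda')$ the \emph{slope}. It is invariant under all translations, because the increments of $h$ are stationary. Hence it is the conditional expectation of $\nabla h$ given the invariant events. The action on $G$ is uniquely ergodic and $U^l$ has mean zero, so the slope is also the conditional expectation of $(v,v^2)$.

We argue by induction on $l$, starting from $U^0=U_0$. Assume that $U^0,\dots,U^l$ have been obtained, and that for $m<l$ one has $U^{m+1}=U^m+2\partial_x^2h^m$, where $h^m$ is a stationary solution of level $m$ which is a function of $\omega$. The difficulty is that a limit of periodic solutions with slope $\kappa$ may have a random slope. The next lemma will exclude this.

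\begin{lem}\label{slope}
The slope of a stationary solution of level $m\le l$ satisfies $\lambda'\ge\lambda(\kappa')$ almost surely.
\end{lem}

\begin{proof}
By ergodic decomposition we may assume that the solution is ergodic, so that its slope is deterministic.

Let $m=0$. The functions $V=\E[v\,|\,\omega]$ and $V'=\E[h_y\,|\,\omega]$ satisfy $V_y=V'_x$ and, by Jensen's inequality, $V'\ge V_x+V^2+U_0$. Convolve them on $G$ with a Bochner--Fej\'er kernel. The results are $\kappa'+H_x$ and $\lambda'+H_y$ for some trigonometric polynomial $H$. By Jensen's inequality again and the continuity of $U_0$,
$$
\lambda'+H_y\ge H_{xx}+(\kappa'+H_x)^2+U_0-\varepsilon,
$$
with $\varepsilon$ as small as we wish. This is the claim.

Assume the claim at level $m<l$, and let $\bar h$ be of level $m+1$. It suffices to find a solution of level $m$ with the slope of $\bar h$. Put $h=h^m$, $v=h_x$, $\bar v=\bar h_x$ and $\rho=e^{\bar h-h}$. If $h$ and $\bar h$ have the same slope we are done. Otherwise $\rho(j\mathbf e)$ decays exponentially as $j\to+\infty$, for a unit vector $\mathbf e$ parallel to an axis.

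By \eqref{burgers}, $\rho_y=((v+\bar v)\rho)_x$. So there is a continuous function $\Omega$ with
$$
\Omega_x=\rho,\qquad \Omega_y=(v+\bar v)\rho=\Omega_{xx}+2v\,\Omega_x .
$$
The last equation says that $\Omega e^h$ solves \eqref{heat} at level $m$. The sequence
$$
X_j=\frac{\Omega((j+1)\mathbf e)-\Omega(j\mathbf e)}{\rho(j\mathbf e)}
$$
is stationary, and $\E\log(1+|X_0|)<\infty$ because $\nabla\log\rho$ and $v+\bar v$ are integrable. Hence $\Omega(j\mathbf e)$ converges almost surely, and we normalize the limit to be zero. For each $z$, the difference $\Omega(z+j\mathbf e)-\Omega(j\mathbf e)$ is $\rho(j\mathbf e)$ times a stationary sequence, so it tends to zero in probability. The normalization is thus translation invariant, and $\Omega/\rho$ is a stationary field.

Since $\Omega$ is strictly increasing in $x$, it has at most one zero on each horizontal line. By stationarity it has almost surely none on the lines with rational $y$. A zero would persist on nearby lines, so $\Omega$ does not vanish at all. The stationary field $W=\rho/\Omega$ solves
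$$
W_x=W(\bar v-v)-W^2 .
$$
For $\beta\in C_c(\R)$ with $0\le\beta\le1$ we have $\E[\beta(W)W_x]=0$, which gives $\E[\beta(W)W^2]\le\E(\bar v-v)^2$. Hence $\E(W^2+|W_x|)<\infty$. Therefore
$$
h+\log|\Omega|=\bar h-\log|W|
$$
is a stationary solution of level $m$, with $x$-derivative $v+W$. It has the slope of $\bar h$, since $\log|W|$ is stationary.
\end{proof}

The following ordering argument is known for the stochastic Burgers equation, see \cite{DGR}.

\begin{lem}\label{order}
Let $h$, $h'$ be jointly stationary solutions of level $l$, with $\E(h_{xx}^2+(h'_{xx})^2)<\infty$. If their slopes in $x$ agree almost surely, then $h_x=h'_x$.
\end{lem}

\begin{proof}
Let $w=h_x-h_x'$ and $f=h_x+h_x'$. Then $w_y=w_{xx}+(fw)_x$. Let $\beta=\beta_\delta$ be a smooth convex approximation of $s_+$, with $0\le\beta'\le1$ and $\beta''\lesssim\delta^{-1}\one_{|s|\le\delta}$. We have
$$
\beta(w)_y=\big(\beta'(w)(w_x+fw)\big)_x-\beta''(w)w_x^2-\beta''(w)\,w\,w_xf .
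$$
By dominated convergence, the last term tends to zero in mean as $\delta\to0$. The two total derivatives have zero expectation, so $\E[\beta''(w)w_x^2]\to0$ as well. Hence $w_+$ solves the same equation as $w$, and so does $(-w)_+$.

Since $f\in L^6_{\rm loc}$, the parabolic Harnack inequality \cite{AS} applies. It shows that a nonnegative solution which is not identically zero is positive for all $x$ and all large $y$. This cannot hold for both $w_+$ and $(-w)_+$. So $w$ has almost surely a constant sign. Its conditional expectation given the invariant events is zero, and therefore $w=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propo3}]
Let $h_n$ be the function $h_\kappa$ of $B_\kappa^lu_n$, with $h_n(0)=0$, and let $v_n=\partial_xh_n$. By Lemmas \ref{darboux} and \ref{moments}, $\|v_n\|_3+\|\partial_xv_n\|_2$ is bounded. The local energy estimate for \eqref{burgers} then bounds $\E\sup_{|y|\le R}\int_{-R}^Rv_n^2\,dx$ for each $R$. Thus $v_n$ is bounded in probability in $L^6_{\rm loc}$, and $h_n$ is bounded in probability in $\mathcal W$. It follows that the laws of $(\omega,h_n,v_n)$ are tight in $G\times C(\R^2)\times L^2_{\rm loc}$.

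Let $(\omega,h,v)$ be a limit in law. By \eqref{shift} and $A_nk\to k$, $h$ is a stationary solution of level $l$. Moreover $\E\,v_x^2<\infty$ and $\E\,v=\kappa$, while $\E\,v^2\le\lambda(\kappa)$ by \eqref{variance} and \eqref{usc}. By Lemma~\ref{slope}, the slope satisfies
$$
\E\,\kappa'=\kappa,\qquad \E\,\lambda(\kappa')\le\E\,\lambda'\le\lambda(\kappa).
$$
Since $\lambda$ is convex and $\kappa$ is extreme, $\kappa'=\kappa$ almost surely.

Take two such limits, possibly equal, and possibly coming from different periodic approximations. Couple them so that they are conditionally independent given $\omega$. The coupling is stationary, so the two fields $v$ coincide by Lemma~\ref{order}. Hence every limit is given by $v(z)=V(\omega+z)$, for one and the same $V\in L^2(G)$. By \eqref{burgers}, $h$ is also a function of $\omega$. We call it $h^l$.

Let $V_n(\omega)$ be the value of $v_n$ at the origin. By stationarity,
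$$
\widehat{V_n}(k)=\E\Big[\overline{e_k(\omega)}\int_{[0,1]^2}v_n(z)e^{-iA_nk\cdot z}dz\Big],\qquad \|V_n\|_{L^2(G)}^2=\E\int_{[0,1]^2}v_n^2 .
$$
The bound on $\|v_n\|_3$ allows us to pass to the limit in both expressions. Therefore $V_n\to V$ in $L^2(G)$. Now for $\varrho\in C_c^\infty(\R^2)$,
$$
\varrho*B_\kappa^{l+1}u_n=\varrho*B_\kappa^lu_n+2\varrho_x*v_n,
$$
and the value of the right-hand side at the origin converges in $L^2(G)$. By Corollary~\ref{coro1}(a), $U_n^{l+1}$ itself converges in $L^2(G)$. Its limit is $U^l+2V_x$, which completes the induction.
\end{proof}

\subsection{Proof of Theorem \ref{theo1}}
By the symmetry $(t,x,y)\mapsto(-t,-x,-y)$ it suffices to consider $t\in[0,T]$. Let $\varepsilon>0$. Proposition~\ref{propo2} gives an extreme point $\kappa$ such that, for all large $n$,
$$
\sup_{0\le t\le T}\big\|U_n(t)-(\cT_\kappa^{\lfloor12\kappa^3t\rfloor}u_n^{\,\cdot})(0)\big\|_{L^2(G)}\le\varepsilon .
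$$
Only finitely many iterates of $\cT_\kappa$ occur here, and each is a translate of an iterate of $B_\kappa$. By Proposition~\ref{propo3} and \eqref{shift}, they converge as $n\to\infty$. Hence $(U_n)$ is a Cauchy sequence in $C([0,T];L^2(G))$. The sequence $(\kappa_j)$ and the limits $U^l$ depend only on $U_0$, so the same is true of the limit $U$.

The function $U_n$ solves \eqref{Fourier} with $(\xi,\eta)$ replaced by $A_nk$. Since $U_n^2\to U^2$ in $L^1(G)$, we obtain the first line of \eqref{Fourier}. If $\xi=0$, then for each $R$ the symbol of $P_R$ vanishes at $A_nk$ for large $n$. Proposition~\ref{propo1} then gives $\widehat U(t,k)=0$. Now test \eqref{KP} for $U(t,\omega+z)$ against a function in $C_c^\infty(\R^3)$. The result is an element of $L^1(G)$ whose Fourier coefficients all vanish. This proves (i).

The conservation law passes to the limit, and so does Proposition~\ref{propo1}, whose constants do not depend on $t$. This proves (ii).

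For (iii), let $U_0^{(m)}\to U_0$ in $\cA$, with decompositions \eqref{data} which converge. Choose a term far enough in a periodic approximation of each $U_0^{(m)}$, so that the corresponding solution is within $1/m$ of $U^{(m)}$ on $[-T,T]$. These terms can be chosen to form a periodic approximation of $U_0$. Hence $U^{(m)}\to U$.

For (iv), let $\mathcal F$ be the convolution with a Bochner--Fej\'er kernel. By \eqref{Fourier},
$$
\frac d{dt}\int_G(\mathcal FU)\,U'=3\int_GU^2\,\mathcal FU'_x-6\int_G(\mathcal FU)\,U'U'_x .
$$
Since $U'$ and $U_x'$ are bounded, we can remove $\mathcal F$ after integrating in time. The same computation with $U$ replaced by $U'$ shows that $\|U'\|_{L^2(G)}$ is constant. Using (ii), we get
$$
\frac d{dt}\int_G(U-U')^2=-6\int_GU_x'\,(U-U')^2,
$$
and Gronwall's lemma gives $U=U'$. This completes the proof of Theorem~\ref{theo1}.\qed

\section{Proof of Theorem \ref{theo2}}
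By the mean ergodic theorem, $u_0$ is orthogonal to the stationary fields which are invariant under translations in $x$. It therefore lies in the mean square closure of the range of $\partial_x$. Mollifications of bounded stationary fields form a core for $\partial_x$. So there are stationary fields $g_n$, bounded together with all their derivatives, such that
$$
\E\,|u_0(0)-\partial_xg_n(0)|^2\longrightarrow0 .
$$
Choose smooth cut-offs $0\le\chi_n\le1$, supported in $(0,L_n)^2$ and equal to $1$ on a square of relative area $1-1/n$. Taking $L_n\to\infty$ fast enough, we can arrange that their first and second derivatives are bounded by $1$, and that $|g_n\nabla\chi_n|\le1/n$. We extend $\partial_x(\chi_ng_n)$ periodically and translate it by an independent uniform point of $(0,L_n)^2$. This defines ensembles $u_n$ which converge in law to $u_0$ in $L^2_{\rm loc}(\R^2)$, with $\|u_n\|_2^2\to\E\,u_0(0)^2$. Comparison with $\partial_x(\chi_ng_m)$, for a large fixed $m$, shows that $(u_n)$ is regular.

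Let $u_n(t)=\Phi_tu_n$. By Corollary~\ref{coro1}(a), the laws of $u_n(t)$ are tight in $L^2_{\rm loc}(\R^2)$ for each $t$. Along a subsequence, the family $(u_n(t))_{t\in\mathbb Q}$ converges in law to a stationary family $(u(t))_{t\in\mathbb Q}$. By Proposition~\ref{propo1}, the random variables $\int_{[0,1]^2}u_n(t)^2$ are uniformly integrable, so $u(t)$ has the same mean square as $u_0$. By Fatou's lemma, the estimates (a) and (c) of Corollary~\ref{coro1} pass to the limit, uniformly in time. Hence $u$ extends to a field on $\R^3$ which is uniformly continuous in mean square. We choose a measurable version of it.

For $\varphi\in C_c^\infty(\R^2)$ and rational $s<t$,
$$
\int_{\R^2}\big(u_n(t)-u_n(s)\big)\varphi_x=\int_s^t\!\!\int_{\R^2}\big(u_n\varphi_{xxxx}+3u_n^2\varphi_{xx}+3u_n\varphi_{yy}\big).
$$
By Corollary~\ref{coro1}(c), the time integral is approximated in mean by Riemann sums over rational times, uniformly for large $n$. The identity therefore holds almost surely for $u$, first for rational and then for all $s$, $t$. Using a countable dense set of test functions, we conclude that $u$ solves \eqref{KP} in $\mathcal D'(\R^3)$ almost surely. This completes the proof of Theorem~\ref{theo2}.\qed

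\end{document}
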